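\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Walk}{\textsc{Walk}}
\newcommand{\Query}{\textsc{Query}}
\newcommand{\Eval}{\textsc{Recompute}}
\newcommand{\Tab}{\textsc{Lookup}}

\title{The price of cache-obliviousness is polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polynomial gaps are established between the number of cache misses of cache-oblivious and of cache-aware algorithms for the same problem. If the block size is only known to be at most $B$, the worst-case loss is a factor $\Theta(\sqrt B)$. If the block size $B$ is known and the cache size $M$ is not, the loss can still be $\Omega(\sqrt B)$, with tall caches. For a data structure problem it can be $\Omega(M)$, with one-word blocks. The lower bounds are unconditional. They hold for all randomized algorithms, with words of logarithmic length and arbitrary encoding of the data, even if the oblivious algorithm is given polynomially larger caches. They rule out any general simulation of cache-aware algorithms by cache-oblivious ones with polylogarithmic loss, answering a question raised when the model was introduced. Earlier gaps were at most logarithmic, or concerned only the schedules of one fixed computation.
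\end{abstract}

\section{Introduction}

The memory of a computer is a hierarchy of caches, whose capacity $M$ and block size $B$ vary between levels and between machines. A \emph{cache-aware} algorithm is tuned to one pair $(M,B)$~\cite{AV88}. A \emph{cache-oblivious} algorithm, as defined by Frigo, Leiserson, Prokop and Ramachandran~\cite{FLPR}, makes the same memory accesses whatever the pair is. For matrix multiplication, the Fourier transform, sorting and many other problems, a single oblivious algorithm matches the classical cache-aware bounds up to a constant factor, at least when the cache is \emph{tall}, that is, when $M\ge B^2$.

This paper studies how much obliviousness can cost in general. The question was posed together with the model~\cite{FLPR,Prokop}, in two directions. Is there a problem for which knowing the cache gives a significant advantage, such as a factor $\log M$? Conversely, can the cache-aware algorithms for a problem always be turned into one oblivious algorithm that loses only, say, a logarithmic factor?

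\paragraph*{Previous and related work}

Brodal and Fagerberg~\cite{BF03} proved that no oblivious comparison sort is optimal without the tall-cache assumption. They also proved that no oblivious algorithm for permuting indivisible items is optimal, even with that assumption. Silvestri~\cite{Sil08} obtained related results for rational permutations. For these problems the loss is $O(\log N)$ on inputs of size $N$, since binary mergesort is oblivious. For comparison-based searching, Bender et al.~\cite{Bender11} showed that the loss tends to the constant $\log_2 e$. For several range reporting problems, oblivious structures with optimal queries need more space than aware ones, by a factor that is at most logarithmic~\cite{AHZ11,AZ11}. All of these results are compatible with a general simulation of logarithmic loss.

The closest result is due to Bilardi and Peserico~\cite{BP01}. They constructed computational directed acyclic graphs for which every schedule is polynomially slower than the optimum on one of two hierarchical memories. Their bound concerns the schedules of a prescribed set of operations, and it does not apply to other algorithms for the same function. In cryptography, Dwork et al.~\cite{DGN03,DNW05} used walks through large tables to force either many cache misses or many calls to a random oracle. We know of no earlier polynomial gap between oblivious and aware algorithms that holds for all algorithms solving a problem.

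\paragraph*{Our results}

We show that no simulation with polylogarithmic loss exists, whichever of the two parameters is hidden. We use two explicit problems: an off-line problem, \Walk, and a static data structure problem, \Query.
\begin{enumerate}
\item If $M$ is known and the block size is either $1$ or $B$, every algorithm for either problem loses a factor $\Omega(\sqrt B)$. This is tight. For every problem, some algorithm loses only $O(\sqrt B)$ on all block sizes up to $B$, given a cache larger by a constant factor.
\item If $B$ is known and $M$ is not, every algorithm for either problem loses a factor $\Omega(\sqrt B)$ on one of two tall caches of size $\Theta(B^2)$.
\item If blocks consist of one word, every algorithm for \Query{} loses a factor $\Omega(M)$ on one of two caches of size $\Theta(M)$.
\end{enumerate}
The lower bounds assume neither indivisibility of the data nor any restriction on the operations. They allow randomization, bounded error and, for \Query, any layout and preprocessing. With suitable parameters they also hold when the oblivious algorithm runs with $M^c$ words of cache against an aware algorithm with $M$ words, for any constant $c$. We note that \Walk{} is a promise problem and that efficient algorithms read only part of its input. Section~\ref{sec:concl} explains why the second feature is hard to avoid.

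Both problems offer a choice between recomputing values from a short description and looking them up in a large table. The work lies in excluding every compromise between the two. We divide the computation into segments, as in Hong and Kung~\cite{HK81} and Sleator and Tarjan~\cite{ST85}, for two caches at once. We bound what the smaller cache can determine through a flow property of the function~\cite{Gri76}, applied to disjoint sub-problems regardless of how they are solved. This is a technique of Bilardi and De Stefani~\cite{BD17}; we need an average-case form of it. We combine it with Miltersen's counting of probe sequences for polynomial evaluation~\cite{Mil95}. A separate argument shows that the larger cache, together with a few adaptively chosen blocks, cannot hold enough precomputed answers. Both arguments use moment estimates of the kind familiar from limited independence~\cite{BR94}.

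Section~\ref{sec:prelim} defines the model and the two problems. Section~\ref{sec:det} gives a short separation for deterministic algorithms and unknown block size, using a textbook problem. Section~\ref{sec:gen} proves the general lower bounds and the matching upper bound.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and $[n]=\{1,\dots,n\}$.

\paragraph*{Model}

The memory consists of $2^w$ words of $w$ bits. A \emph{cache} is a pair $(M,B)$ of powers of two with $M\ge 2B$. It holds $M/B$ aligned blocks of $B$ words, is initially empty, and uses optimal off-line replacement~\cite{FLPR}. Loading a block is a \emph{miss}.

Our upper bounds are word-RAM programs with $O(1)$ registers. Our lower bounds allow more general algorithms. A deterministic algorithm has a \emph{state}, of a number of words bounded in each statement, which determines its next read or write. The next state is an arbitrary function of the current state and of the word read. A randomized algorithm is a probability distribution over deterministic ones. An algorithm may depend on the size parameters of the problem and on the list of candidate caches. It does not know which candidate is in use.

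\paragraph*{Preliminary definitions}

Fix a problem and its size parameters. Let $Q_\alg(M,B)$ be the maximum, over the inputs, of the expected number of misses of algorithm $\alg$. Let $\OPT(M,B)$ be the infimum of this quantity over the word-RAM programs that solve the problem.

\begin{definition}[Loss]
For an integer $c\ge1$, the \emph{$c$-loss} of $\alg$ on the cache $(M,B)$ is $Q_\alg(M^c,B)/\OPT(M,B)$. The \emph{loss} is the $1$-loss.
\end{definition}

\begin{definition}[Segments]
Given a cache $(M,B)$, divide the accesses of an execution greedily into maximal \emph{segments}, each touching at most $2M/B$ distinct blocks. An access is \emph{fresh} if it is the first access to its block in its segment. At any time, the \emph{resident} blocks are those touched so far by the segment of the most recent access. Initially there are none.
\end{definition}

The resident blocks depend only on the past, unlike the contents of an optimally managed cache. The next two lemmas are proved in Appendix~\ref{app}.

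\begin{lemma}\label{lem:seg}
In any execution, the number of fresh accesses is at most three times the number of misses. If a block is accessed during an interval of time and is not resident at its start, then the first access to it in the interval is fresh.
\end{lemma}

\begin{lemma}\label{lem:reblock}
For every program $\alg$ and cache $(M,\beta)$ there is an equivalent program $\alg'$, using $4M$ additional words of memory, such that
$Q_{\alg'}(8M,B)=O(\lceil \beta/B\rceil\, Q_\alg(M,\beta))$ for all $B\le M$.
\end{lemma}

\paragraph*{The record evaluation problems}

The problems are defined for an \emph{outer} cache $(M_1,B_1)$ and an \emph{inner} cache $(M_2,B_2)$, with $M_1\ge M_2$ and $B_1\ge B_2$. Thus each inner block lies within one outer block. Let $k$ and $L$ be powers of two with $64\le k\le L$, and let $T\ge1$ be an integer. Set
\begin{equation}\label{eq:param}
D=64kLB_2,\qquad J=\lceil 2^{16}M_2/D\rceil,\qquad U=2^{12}L(M_1+kB_1)w,
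\end{equation}
and let $W$ be the least power of two with $W\ge 100L^3T^2$. We assume that $W\le 2^w$ and that the inputs and tables described below fit in memory. In particular $JD\le2^w$ and $U\le 2^w$.

Let $\F$ be the field with $2^{Lw}$ elements, each occupying $L$ words. It is represented by a fixed irreducible polynomial, which is supplied with the input. Let $\G=\{0,1\}^{\log W}$, with bitwise addition, and let $\pi:\F\to\G$ keep the last $\log W$ bits of an element. The map $\pi$ is additive and surjective.

\begin{definition}[Data and records]
The \emph{data} consist of polynomials $p_1,\dots,p_J$ over $\F$ of degree less than $D/L$, each occupying $D$ consecutive words, and of \emph{keys} $\alpha_{r,u}\in\F$ for $r\in[k]$ and $u\in[U]$. For $i\in[U]^k$, write $\alpha_i=(\alpha_{1,i_1},\dots,\alpha_{k,i_k})$.

A \emph{record} is a tuple $\rho=(j,z,i,x)\in[J]\times\G\times[U]^k\times\F^k$. It is \emph{valid} if $x=\alpha_i$. Its \emph{value} is
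\[
H(\rho)=z+\sum_{r=1}^k\pi\bigl(p_j(x_r)\bigr)\in\G .
\]
\end{definition}

A valid record thus carries $k$ keys together with their serial numbers. It occupies at most $2kL$ words.

In \Query, the data are preprocessed at no cost into an arbitrary content of the memory. Then $T$ valid records are presented one at a time, and the value of each must be reported before the next arrives. As usual for data structures, reading the current query is free. The algorithm may write to memory at any time. Each answer must be correct with probability at least $2/3$.

In \Walk, which we use only when $B_1=2kL$, the input is stored in memory and every access is charged. The input consists of the data and of $T+1$ \emph{layers}, numbered from $0$ to $T$. Each layer has $W$ \emph{nodes}, indexed by $\G$. A node is an outer block holding a record, promised to be valid, padded with zeros. Let $v_0$ be node $0$ of layer $0$. Let $v_{s+1}$ be the node of layer $s+1$ whose index is the value of the record in $v_s$. The algorithm must output the first bit of the field $z$ of $v_T$, with probability at least $2/3$.

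\paragraph*{Properties of the two basic algorithms}

Algorithm \Eval{} obtains $H(\rho)$ by evaluating $p_j$ at $x_1,\dots,x_k$. Algorithm \Tab{} builds a table of all $JkU$ values $\pi(p_j(\alpha_{r,u}))$, and obtains $H(\rho)$ by adding $k$ table entries to $z$. Both are deterministic. The following lemma is also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:algs}
To process a record, \Eval{} touches only the record, the $D$ words of $p_j$, and a fixed area of $8L$ consecutive words. \Tab{} solves \Query{} with $O(kT)$ accesses. It also solves \Walk{} with $O(kT)$ accesses if $T\ge T_0$, where $T_0=JkUDLw^2$.
\end{lemma}

\section{Lower bounds for deterministic algorithms}\label{sec:det}

We first treat a restricted case: only the block size is unknown, the layout of the input is fixed, and the algorithm is deterministic. A \emph{local minimum} of a matrix is an entry that does not exceed any of its horizontal and vertical neighbours. The algorithms and the adversary below follow Llewellyn, Tovey and Trick~\cite{LTT89}.

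\begin{theorem}[Loss for local minima]\label{thm:local}
Let $h\ge2$ be a power of two, $B=h^2$ and $M\ge2B$. Consider an $h\times h^2$ matrix stored in row-major order from address $0$. Every deterministic algorithm that finds a local minimum has loss $\Omega(\sqrt B/\log B)$ on $(M,1)$ or on $(M,B)$.
\end{theorem}

\begin{proof}
If the minimum of a row does not exceed the minima of the adjacent rows, it is a local minimum of the matrix. Binary search on the sequence of row minima finds such a row after scanning $O(\log h)$ rows. Each row is one block of size $B$, so $\OPT(M,B)=O(\log h)$. The same search on columns gives $\OPT(M,1)=O(h\log h)$. It therefore suffices to show that, on some input, the algorithm accesses at least $h-1$ rows or at least $h^2-1$ columns.

Make the algorithm access the entry that it reports, which adds at most one row and one column. An adversary hands out the values $h^3,h^3-1,\dots,1$ in this order. While some row and some column are untouched, it maintains two invariants on the set $C$ of cells without a value.
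\begin{enumerate}
\item[(a)] $C$ is connected and contains all untouched rows and columns.
\item[(b)] Every cell outside $C$ has a neighbour that is smaller or lies in $C$.
\end{enumerate}
Suppose that a cell $y\in C$ is accessed, and that some row and some column remain untouched. The untouched rows and columns form a connected set, so they lie in one component $C'$ of $C\setminus\{y\}$. The set $K=C\setminus C'$ is connected. The adversary gives the next values to the cells of $K$, in order of decreasing distance from $y$ within $K$, and replaces $C$ by $C'$. Every cell of $K$ other than $y$ has a smaller neighbour, and $y$ has a neighbour in $C'$. The new values are below all earlier ones, so both invariants are preserved.

Suppose that the algorithm stops while a row and a column are untouched. The adversary then gives the remaining values to $C$. By (b), the reported entry is not a local minimum. Hence a correct algorithm touches all rows or all columns on some input.
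\end{proof}

\section{Lower bounds for general algorithms}\label{sec:gen}

Theorem~\ref{thm:local} counts only first accesses to the input. Such a count is independent of $M$, and it is of no use once the algorithm chooses the layout. To remove these restrictions we must control what an algorithm can achieve with arbitrary precomputed information. We begin with two probabilistic lemmas. The first is the flow property: a product of many signs of a random polynomial has almost no correlation with any fixed function.

\begin{lemma}\label{lem:flow}
Let $p$ be a uniformly random polynomial over $\F$ of degree less than $n=D/L$, and let $\psi:\F\to\{\pm1\}$ be a nontrivial additive character. Let $k/2\le d\le k$, fix $g:\F^d\to[-1,1]$, and set
\[
S=\E_{x\in\F^d}\Bigl[g(x)\prod_{r=1}^d\psi(p(x_r))\Bigr].
\]
Then $\Pr_p\bigl[|S|>2^{-kLw/16}\bigr]\le2^{-Dw/16}$.
\end{lemma}

\begin{proof}
Let $\mu=n/k=64B_2$, which is even. Expand $S^\mu$ as an average over sequences of $d\mu$ points of $\F$, and note that $n/2\le d\mu\le n$. The values of $p$ at up to $n$ distinct points are independent and uniform. Hence the product of the $d\mu$ signs has expectation zero, unless the sequence can be split into pairs of equal points. There are at most $n^{d\mu/2}$ pairings. Since $n\le2^w\le|\F|^{1/2}$,
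\[
\E_p[S^\mu]\le(n/|\F|)^{d\mu/2}\le|\F|^{-n/8}=2^{-Dw/8}.
\]
As $(2^{-kLw/16})^\mu=2^{-Dw/16}$, Markov's inequality gives the claim.
\end{proof}

The second lemma transfers such a bound from all tuples of field elements to the tuples of keys.

\begin{lemma}\label{lem:keys}
Let $m=16(M_1+kB_1)w$, so that $U=256mL$. Let $G:[U]^k\times\F^k\to[-1,1]$. Suppose that for every $i$, every $P\subseteq[k]$ with $|P|\ge k/2$, and every choice of $(x_r)_{r\notin P}$, the average of $G(i,x)$ over $(x_r)_{r\in P}$ has absolute value at most $\eta=2^{-kLw/32}$. If the keys are independent and uniform, then
\[
\Pr_\alpha\Bigl[\,\bigl|\E_{i\in[U]^k}\,G(i,\alpha_i)\bigr|>4L^{-k/8}\Bigr]\le2^{-m}.
\]
\end{lemma}

\begin{proof}
Let $S=\E_iG(i,\alpha_i)$. For independent uniform tuples $i^1,\dots,i^m$,
\[
\E_\alpha[S^m]=\E_{i^1,\dots,i^m}\,\E_\alpha\prod_{u=1}^mG(i^u,\alpha_{i^u}).
\]
Call a position $(u,r)$ \emph{private} if $i^u_r\ne i^{u'}_r$ for all $u'\ne u$. Call the tuple $i^u$ \emph{isolated} if it has at least $k/2$ private positions.

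Suppose that at least $m/2$ tuples are isolated. Condition on all keys except those at private positions of isolated tuples. Each remaining key occurs in one factor only, so the factors are independent. The factor of an isolated tuple has mean at most $\eta$ in absolute value. The inner expectation is therefore at most $\eta^{m/2}\le L^{-km/8}$ in absolute value.

Suppose instead that fewer than $m/2$ tuples are isolated. Then more than $km/4$ positions are not private. At least half of them are \emph{repeats}, meaning that $i^u_r=i^{u'}_r$ for some $u'<u$. If the positions are revealed in lexicographic order, each is a repeat with conditional probability at most $m/U$. This case thus has probability at most
\[
2^{km}(m/U)^{km/8}=L^{-km/8}.
\]
Altogether $\E[S^m]\le2L^{-km/8}$. Since $m$ is even, Markov's inequality bounds the probability in the statement by $2\cdot4^{-m}\le2^{-m}$.
\end{proof}

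We now describe what an algorithm can do with few misses in both caches. The two budgets are
\begin{equation}\label{eq:budget}
t=\frac{kL}{64}\quad\text{inner blocks},\qquad a=\Bigl\lfloor\frac{k\log L}{32w}\Bigr\rfloor\quad\text{outer blocks}.
\end{equation}

\begin{definition}[Probe scheme]
A \emph{probe scheme} assigns a decision tree $\tree(y,\rho)$ of depth at most $t$ to each string $y$ of $7M_2w$ bits and each record $\rho$, valid or not. An internal vertex \emph{probes} an inner block and branches on its content. Every vertex carries a \emph{guess} in $\G$.

Let $X$ be a content of the memory and $Z$ a set of at most $2M_1/B_1$ outer blocks. A vertex on the path that $X$ determines in $\tree(y,\rho)$ is \emph{cheap} if the probes leading to it meet at most $a$ outer blocks outside $Z$. The scheme \emph{succeeds} on $(y,X,Z,\rho)$ if some cheap vertex has guess $H(\rho)$.
\end{definition}

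\begin{lemma}\label{lem:main}
Fix a probe scheme. Let the data be uniformly random, and let $\rho$ be a uniformly random valid record. Let $(y,X,Z)$ be random variables that may depend arbitrarily on the data but, given the data, are independent of $\rho$. Then the scheme succeeds with probability at most $1/50$.
\end{lemma}

\begin{proof}
A \emph{transcript} $\sigma$ is a sequence of at most $t$ pairs, each consisting of the address of an inner block and a content for it. Let $\chi$ be a nontrivial character of $\G$. If the probes and answers in $\sigma$ lead from the root of $\tree(y,\rho)$ to a vertex with guess $\gamma$, set
\[
f_{y,\sigma,\chi}(\rho)=\chi(\gamma+H(\rho)).
\]
Otherwise set $f_{y,\sigma,\chi}(\rho)=0$. We show that, for almost all data, these functions have small averages for all $y$, $X$ and $Z$ simultaneously.

\emph{Step 1: the polynomials.}
Say that $y$ \emph{exposes} $j$ if there are $\sigma$, $\chi$, $z$, $i$, a set $P\subseteq[k]$ with $|P|\ge k/2$, and values $(x_r)_{r\notin P}$ such that
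\begin{equation}\label{eq:expose}
\bigl|\E_{(x_r)_{r\in P}}\,f_{y,\sigma,\chi}(j,z,i,x)\bigr|>2^{-kLw/16}.
\end{equation}
Fix all these choices and let $\psi=\chi\circ\pi$. Then $f_{y,\sigma,\chi}$ is the product of $\prod_{r\in[k]}\psi(p_j(x_r))$ and a function with values in $\{-1,0,1\}$ that does not depend on the data. The factors with $r\notin P$ only affect the sign of the average. By Lemma~\ref{lem:flow}, \eqref{eq:expose} has probability at most $2^{-Dw/16}$.

There are at most $(2^{(B_2+1)w}+1)^t\le2^{3B_2tw}$ transcripts. The logarithm of the total number of choices is therefore at most
\[
(3B_2t+2+2k+kL)\,w\le2kLB_2w=Dw/32.
\]
So a fixed $y$ exposes a fixed $j$ with probability at most $2^{-Dw/32}$. This event depends only on $p_j$, so the events for different $j$ are independent. The probability that some $y$ exposes at least $J/100$ indices is at most
\[
2^{7M_2w}\cdot2^J\cdot2^{-JDw/3200}\le2^{7M_2w-JDw/6400}\le2^{-3w},
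\]
where we used $D\ge2^{18}$ and $JD\ge2^{16}M_2$. Fix polynomials for which no $y$ does so.

\emph{Step 2: the keys.}
A \emph{view} $V$ consists of at most $2M_1/B_1$ unmarked and at most $a$ marked outer blocks, all distinct, with a content for each. A transcript \emph{fits} $V$ if all its blocks lie within blocks of $V$, its contents agree with $V$, and it meets every marked block. For $y$, $V$, $\chi$, $z$, and an index $j$ not exposed by $y$, define
\[
G_{y,V,\chi,j,z}(i,x)=\frac1{t+1}\sum_{\sigma\text{ fits }V}f_{y,\sigma,\chi}(j,z,i,x).
\]
This function does not depend on the keys. For a given record, the transcripts with a nonzero term are prefixes of one path of the tree, because $V$ fixes the answers. Hence $|G_{y,V,\chi,j,z}|\le1$.

A fitting transcript is determined by its addresses. There are thus at most $(2^w+1)^t\le2^{kLw/32}$ terms. Since $j$ is not exposed, the function satisfies the hypothesis of Lemma~\ref{lem:keys}.

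There are at most $2^{(6M_1+3kB_1)w}$ views. The number of tuples $(y,V,\chi,j,z)$ is then at most $2^{(13M_1+3kB_1+3)w}\le2^{m-3w}$, with $m$ as in Lemma~\ref{lem:keys}. So, except with probability $2^{-3w}$, all of them satisfy
\begin{equation}\label{eq:bias}
\bigl|\E_i\,G_{y,V,\chi,j,z}(i,\alpha_i)\bigr|\le4L^{-k/8}.
\end{equation}
Fix keys for which this holds.

\emph{Step 3: the record.}
Fix any value of $(y,X,Z)$. By the independence assumption, the fields $j,z,i$ of $\rho$ are still uniform. Fix $z$ and an index $j$ not exposed by $y$. Let $\nu(i)$ be the number of cheap vertices with a correct guess for the record $(j,z,i,\alpha_i)$.

For a set $R$ of at most $a$ outer blocks outside $Z$, let $V_R$ be the view with unmarked blocks $Z$, marked blocks $R$, and contents taken from $X$. The transcript of a cheap vertex fits exactly one $V_R$. Conversely, a vertex whose transcript fits some $V_R$ is cheap. The indicator of $\gamma=H(\rho)$ equals $\frac1W\bigl(1+\sum_\chi\chi(\gamma+H(\rho))\bigr)$, where the sum is over the nontrivial characters. As there are at most $t+1$ cheap vertices,
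\[
\nu(i)\le\frac{t+1}{W}\Bigl(1+\sum_\chi\sum_RG_{y,V_R,\chi,j,z}(i,\alpha_i)\Bigr).
\]
By \eqref{eq:budget}, there are at most $2^{2wa}\le L^{k/16}$ sets $R$. Using \eqref{eq:bias} and $64\le k\le L$, we obtain
\[
\E_i\,\nu(i)\le(t+1)\Bigl(\frac1W+4L^{-k/16}\Bigr)\le\frac{L^2}{32}\bigl(L^{-3}+4L^{-4}\bigr)\le\frac1{1000}.
\]
Adding the exposed indices and the two exceptional events, the probability of success is at most $\frac1{1000}+\frac1{100}+2\cdot2^{-3w}\le\frac1{50}$.
\end{proof}

We can now prove the trade-off between the two caches.

\begin{theorem}[Trade-off between two caches]\label{thm:trade}
Let $\alg$ be a randomized algorithm for \Query{} or for \Walk{} whose state has at most $M_2$ words. Then
\begin{equation}\label{eq:trade}
\frac{w}{\log L}\,Q_\alg(M_1,B_1)+\frac1L\,Q_\alg(M_2,B_2)\ \ge\ \frac{kT}{6400}.
\end{equation}
\end{theorem}

\begin{proof}
Choose the data uniformly, and then choose all records independently and uniformly among the valid ones. Let $Q_1,Q_2$ be the numbers of misses in the outer and inner cache. Let $\Phi_1,\Phi_2$ be the corresponding numbers of fresh accesses. Since $a+1\ge k\log L/(32w)$ and $t=kL/64$, it suffices to prove
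\begin{equation}\label{eq:goal}
\frac{\E Q_1}{a+1}+\frac{\E Q_2}{t}\ge\frac T{100}.
\end{equation}
Call an interval of the execution \emph{light} if it has at most $a$ fresh accesses for the outer cache and at most $t$ for the inner cache. Call it \emph{heavy} otherwise. The number of heavy intervals in a disjoint family is at most $\Phi_1/(a+1)+\Phi_2/t$.

A \emph{snapshot} consists of the state of the algorithm and the addresses and current contents of the resident inner blocks. Together with one further address, it can be written in $7M_2w$ bits. Below we apply Lemma~\ref{lem:main} to each deterministic algorithm in the support of $\alg$, and then average.

\emph{The problem \Query.}
Define $\tree(y,\rho)$ by simulating the algorithm on the query $\rho$ from the snapshot $y$. When the simulation accesses an inner block that is neither in $y$ nor already probed, the tree probes it. Writes are applied to the simulation's own copies of the blocks. A vertex is a leaf if it has depth $t$ or if no further probe occurs. Its guess is the answer, if the simulation reports one before needing another probe, and $0$ otherwise. Strings $y$ that encode no snapshot receive arbitrary trees.

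Consider the start of the $s$-th query. Let $y$ be the snapshot, $X$ the content of the memory, and $Z$ the set of resident outer blocks. Given the data, these are independent of the $s$-th record. By Lemma~\ref{lem:seg}, distinct probes correspond to distinct fresh inner accesses. Likewise, distinct outer blocks outside $Z$ that contain probes correspond to distinct fresh outer accesses. So the scheme succeeds whenever the query is light and correctly answered.

By Lemma~\ref{lem:main}, each query is heavy with probability at least $2/3-1/50>3/5$. Hence $\E\Phi_1/(a+1)+\E\Phi_2/t\ge3T/5$, and Lemma~\ref{lem:seg} gives \eqref{eq:goal}.

\emph{The problem \Walk.}
We may assume that $\E Q_1\le(a+1)T/100\le kT/100$, since otherwise \eqref{eq:goal} holds. The first access to a node is an outer miss. Thus, with probability at least $99/100$, at most $kT$ distinct nodes are accessed.

Let $\tau_s$ be the time of the first access to $v_s$, or $\infty$ if there is none. We use the following observation three times. The position of $v_s$ is determined by the data and the earlier layers. If we condition on these and on all other nodes except $v_s$, then the execution before time $\tau_s$ is fixed, and the record in $v_s$ is still uniform.

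First, conditioned on $\tau_T=\infty$, the output is correct with probability $1/2$. Hence $\Pr[\tau_T<\infty]\ge1/3$.

Second, say that a \emph{jump} occurs at $s<T$ if $\tau_{s+1}<\tau_s$ and $v_{s+1}$ is among the first $kT$ distinct nodes accessed. Under the conditioning above, the field $z$ of $v_s$ makes $v_{s+1}$ uniform in its layer. A jump at $s$ therefore has probability at most $kT/W\le1/(100T)$.

Let $\mathcal E$ be the event $\tau_0<\tau_1<\dots<\tau_T<\infty$. It holds if $v_T$ is accessed, at most $kT$ nodes are accessed, and no jump occurs. So $\Pr[\mathcal E]\ge1/3-2/100$. On $\mathcal E$, the \emph{stages} $(\tau_s,\tau_{s+1}]$, for $0\le s<T$, are disjoint intervals.

Third, we bound the probability of a light stage. Let $y$ consist of the snapshot just before time $\tau_s$ and the address of $v_s$. Let $X$ be the content of the memory at that time, with $v_s$ replaced by zeros. Let $Z$ be the set of resident outer blocks. If $\tau_s=\infty$, use a fixed triple instead. By the observation, given the data, $(y,X,Z)$ is independent of the record $\rho$ in $v_s$.

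Define $\tree(y,\rho)$ by simulation as before, with two changes. The node named in $y$ is taken to contain $\rho$ and is never probed. The guess at a vertex is the index of the node containing the last block probed, or $0$ if there is no such node.

Suppose that $\mathcal E$ holds and stage $s$ is light. The access at time $\tau_{s+1}$ is to a node never touched before, so it causes a probe. The access at time $\tau_s$ causes none. By Lemma~\ref{lem:seg}, there are at most $t$ probes up to and including time $\tau_{s+1}$, and they meet at most $a$ outer blocks outside $Z$. The vertex that they reach is cheap. Its guess is the index of $v_{s+1}$, which is $H(\rho)$. So the scheme succeeds.

By Lemma~\ref{lem:main}, the probability that $\mathcal E$ holds and stage $s$ is heavy is at least $1/3-2/100-1/50>1/4$. Hence $\E\Phi_1/(a+1)+\E\Phi_2/t\ge T/4$, and Lemma~\ref{lem:seg} gives \eqref{eq:goal}.
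\end{proof}

\begin{corollary}[Price of obliviousness]\label{cor:price}
Fix an integer $c\ge1$ and write $M'=2^{17}M^c$. In each case below, for infinitely many $M$, there are size parameters with input size $N=M^{\Theta(1)}$ and word length $w=\Theta(\log N)$ for which every randomized algorithm with at most $M$ words of state has the stated $c$-loss.
\begin{enumerate}
\item[(i)] For \Walk{} and \Query, with $M=B^2$: $\Omega(\sqrt B)$ on $(M,1)$ or on $(M,B)$.
\item[(ii)] For \Walk{} and \Query, with $M=B^2$: $\Omega(\sqrt B)$ on $(M,B)$ or on $(M',B)$.
\item[(iii)] For \Query, with queries of at most $M$ words: $\Omega(M)$ on $(M,1)$ or on $(M',1)$.
\end{enumerate}
The implied constants depend only on $c$.
\end{corollary}

\begin{proof}
Let $L$ be a large power of two, and choose the parameters as follows.
\[
\begin{array}{c|c|c|c|c|c|c}
 & k & B & M & (M_1,B_1) & (M_2,B_2) & T\\\hline
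\text{(i)} & L & 2L^2 & B^2 & (M^c,B) & (M^c,1) & T_0\\
\text{(ii)} & L & 2L^2 & B^2 & ((M')^c,B) & (M^c,B) & T_0\\
\text{(iii)} & 64 & 1 & 128L & ((M')^c,1) & (M^c,1) & MM'
\end{array}
\]
All quantities are bounded by polynomials in $L$ and $w$. So everything fits in memory when $w$ is a sufficiently large constant multiple of $\log L$. Theorem~\ref{thm:trade} then gives
\begin{equation}\label{eq:either}
Q_\alg(M_1,B_1)=\Omega(kT)\qquad\text{or}\qquad Q_\alg(M_2,B_2)=\Omega(kLT).
\end{equation}
By Lemma~\ref{lem:algs}, \Tab{} incurs $O(kT)$ misses on any cache. The second alternative in \eqref{eq:either} therefore gives $c$-loss $\Omega(L)$ on the first cache listed in each case. This is the required bound. For the first alternative we compare with \Eval{} on the second cache listed.

In case (i), $D=32B$. Each record requires $O(1)$ blocks of size $B$, and these fit in the cache together. Hence $\OPT(M,B)=O(T)$, and the $c$-loss is $\Omega(k)=\Omega(\sqrt B)$.

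In cases (ii) and (iii), $D=32M$ and $JD=M'/2$. A cache of size $M'$ can keep all the polynomials and the work area, with room for the current record. In case (ii) this gives $\OPT(M',B)=O(T+M'/B)=O(T)$, and the $c$-loss is $\Omega(\sqrt B)$. In case (iii) it gives $\OPT(M',1)=O(M')$, and the $c$-loss is $\Omega(T/M')=\Omega(M)$.
\end{proof}

No problem has a larger gap than the one in part (i).

\begin{theorem}[Upper bound for unknown block size]\label{thm:upper}
For every problem, input size and cache $(M,B)$, there is a program $\alg$ such that
\[
Q_\alg(64M,B')=O(\sqrt B)\cdot\OPT(M,B')\qquad\text{for all block sizes }B'\le B.
\]
\end{theorem}

\begin{proof}
Let $\beta$ be a power of two within a factor $2$ of $\sqrt B$, with $\beta\le B$. Applying Lemma~\ref{lem:reblock} to programs for $(M,B')$ gives
$\OPT(8M,\beta)=O(\lceil B'/\beta\rceil)\cdot\OPT(M,B')$.
Now take a program that is optimal for $(8M,\beta)$ within a factor $2$, and apply Lemma~\ref{lem:reblock} to it. The resulting program $\alg$ does not depend on $B'$, and
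\[
Q_\alg(64M,B')=O\bigl(\lceil\beta/B'\rceil\,\lceil B'/\beta\rceil\bigr)\cdot\OPT(M,B').
\]
One of the two ceilings equals $1$, and the other is $O(\sqrt B)$.
\end{proof}

Corollary~\ref{cor:price}(i) with $c=2$ covers the constant-factor enlargement of the cache used in Theorem~\ref{thm:upper}. With that enlargement allowed, the worst-case price of not knowing the block size is therefore $\Theta(\sqrt B)$.

\section{Conclusions}\label{sec:concl}

Hiding either parameter of the cache can cost a polynomial factor, whatever the algorithm. In our examples one bit of information about the machine, used to choose between \Eval{} and \Tab, is worth that factor. Theorem~\ref{thm:trade} also applies to an algorithm that knows an entire multilevel hierarchy. Such an algorithm cannot be close to optimal at two of the levels simultaneously.

Our off-line problems can be solved without reading the whole input. Removing this feature, for non-uniform algorithms such as those allowed here, would require new circuit lower bounds. Indeed, a Boolean circuit of size $N^{1+o(1)}$ can be evaluated obliviously with $O(1+N^{1+o(1)}/B)$ misses on every tall cache, by time-forward processing~\cite{Chiang95,Arge07}. A loss of $N^{\Omega(1)}$ on tall caches, for a function that requires a full scan, would thus imply that its circuits have size $N^{1+\Omega(1)}$.

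The price of an unknown block size is now determined up to a constant factor. For an unknown cache size we have only lower bounds. It remains open whether some explicit problem has a loss that is superpolynomial in the size of the larger cache.

\appendix
\section{Properties of segments and of the basic algorithms}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:seg}]
Let $Q$ be the number of misses. If there is only one segment, the number of fresh accesses is the number of distinct blocks touched, which is at most $Q$.

Otherwise, each segment but the last touches exactly $2M/B$ blocks. At most $M/B$ of them are in the cache when the segment starts, so it incurs at least $M/B$ misses. These segments therefore contain at most $2Q$ fresh accesses. The last segment contains at most $2M/B$. This is at most $Q$, because the first segment starts with an empty cache.

For the second claim, consider the first access to the block in the interval. It belongs either to the segment that was current when the interval started, or to a segment that began within the interval. In neither case has that segment touched the block before.
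\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reblock}]
The program $\alg'$ simulates $\alg$ and keeps the resident blocks for $(M,\beta)$, each with its address, in consecutive slots of a reserved area. The area has $(2M/\beta)(\beta+1)\le4M$ words. Each access of $\alg$ is served by searching the occupied slots. On a fresh access, $\alg'$ copies the block into the first free slot. If no slot is free, it first writes all slots back and empties the area. It also writes them back at the end.

A cache $(8M,B)$ with $B\le M$ can keep the whole area and still has a block available for copying. A fresh access causes one copy into the area and at most one copy out of it. It also extends the part of the area used so far by at most $\beta+1$ words. Each of these costs $O(\lceil\beta/B\rceil)$ misses. The claim follows from Lemma~\ref{lem:seg}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:algs}]
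Two elements of $\F$ can be multiplied by shifting and adding, with $O((Lw)^2)$ operations. Horner's rule then evaluates $p_j$ at one point with $O(DLw^2)$ operations. It needs space for the modulus, the point, the running value and two temporary elements, which fit in $8L$ words. The modulus is copied there once, at the start. This proves the claim about \Eval.

Building the table of \Tab{} takes $JkU$ such evaluations, hence $O(T_0)$ accesses. In \Query{} this is part of the preprocessing. Afterwards, each record is processed by reading its $k+2$ words $j,z,i_1,\dots,i_k$ and $k$ table entries.
\end{proof}

\end{document}
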